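\documentclass[twoside,centertags]{amsart}
\usepackage[cmtip,all]{xy}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\KH}{\mathit{KH}}
\newcommand{\Der}{\mathscr D}
\newcommand{\perf}{\operatorname{Perf}}
\newcommand{\cone}{\operatorname{Cone}}
\newcommand{\ob}{\operatorname{Ob}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\mat}{\operatorname{Mat}_\infty}
\newcommand{\colim}{\mathop{\operatorname{colim}}}
\newcommand{\To}{\longrightarrow}

\begin{document}

\title{Every $K(\Z)$-module is the $K$-theory of a ring}
\author{Claude}
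\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a spectrum is the non-connective algebraic $K$-theory of a unital ring if and only if it admits a module structure over $K(\Z)$. In particular, the $K$-groups of a ring can be prescribed arbitrarily, in all degrees at once. The rings come from cell complexes of linear categories whose cells are attached along full subcategories. We also show that every connective differential graded algebra has the same localizing invariants as an ordinary algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question of which homotopy types occur in algebraic $K$-theory has been answered for several kinds of input. Thomason \cite{Tho95} proved that every connective spectrum comes from a symmetric monoidal category. Ramzi, Sosnilo and Winges \cite{RSW24} proved that every spectrum is the non-connective $K$-theory of a stable $\infty$-category, and later that every localizing motive is the motive of such a category \cite{RSW25}. For rings there is an obstruction. The spectrum $K(R)$ is a module over $K(\Z)$, and this excludes, for instance, the Morava $K$-theories of height at least two \cite{Mit90}.

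The positive results for rings and additive categories control either one homotopy group or spectra of a special form. Any abelian group is $K_0$ of a ring \cite{Ber74,BD78}. Leavitt path algebras over a field $k$ realize cofibers of integer matrices acting on sums of copies of $K(k)$ \cite{ABC09}. Bounded categories realize $\Sigma X\wedge K(k)$ for a finite complex $X$ \cite{PW89}, and stable $C^*$-algebras realize their topological $K$-theory \cite{SW92}. We know of no earlier solution of the realization problem for rings, even at the level of homotopy groups.

We show that the module structure is the only obstruction. Rings and algebras are associative, unital and ungraded unless we say otherwise, and $K$ is non-connective $K$-theory.

\begin{thm}\label{main}
Let $k$ be a regular Noetherian commutative ring. Every $K(k)$-module spectrum is equivalent, as a module, to $K(R)$ for some $k$-algebra $R$. In particular, a spectrum is the $K$-theory of a ring if and only if it admits a $K(\Z)$-module structure.
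\end{thm}

\begin{cor}\label{groups}
Let $k$ be $\Z$ or a field. For any family of abelian groups $\{G_n\}_{n\in\Z}$ there is a $k$-algebra $R$ with $K_n(R)\cong G_n$ for all $n\in\Z$. Moreover, every connected Eilenberg--MacLane space with abelian homotopy group has the homotopy type of $BGL(R)^+$ for some $k$-algebra $R$.
\end{cor}

Theorem \ref{main} cannot be obtained by replacing the categories of \cite{RSW25} with rings having the same motive. The Hochschild homology of an ordinary algebra is connective, so not even the desuspension of the motive of $k$ is the motive of an algebra. We avoid this difficulty by means of Weibel's homotopy $K$-theory $\KH$, and deduce Theorem \ref{main} from the following relative statement. Recall that $R$ is \emph{$K$-regular} if $K(R)\to K(R[t_1,\dots,t_n])$ is an equivalence for all $n$. In that case $K(R)\simeq\KH(R)$.

\begin{thm}\label{relative}
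Let $k$ be any commutative ring, $A$ a $k$-algebra, and $\varphi\colon\KH(A)\to M$ a map of $\KH(k)$-modules. There are a $K$-regular $k$-algebra $R$, a not necessarily unital homomorphism $A\to R$, and an equivalence of modules $\KH(R)\simeq M$ which identifies the induced map with $\varphi$.
\end{thm}

The starting point of the proof is Muro's construction of the Dwyer--Kan model structure on enriched categories \cite{Mur15}. He attaches a two-object category along the endomorphisms of one of its objects, so that the target of the attaching map remains a full subcategory of the push-out \cite[\S10]{Mur15}. His homotopical control comes from two properties: morphism objects are well behaved as modules over endomorphism monoids, and \emph{reduced composition morphisms} behave like cofibrations \cite[\S\S5 and 7]{Mur15}. We use a linear version of these two properties. It is preserved by arbitrary push-outs, and it forces those push-outs to induce push-outs of $K$-theory spectra. We can thus attach cells in $K$-theory without leaving ordinary linear categories. As with Muro's intervals, the cells may have many objects and large endomorphism rings. All that matters is their effect on the invariant.

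Other ingredients have their own history. The cone ring goes back to Karoubi--Villamayor and Wagoner \cite{KV71,Wag72}, and our mapping cone is a many-object form of the classical one. Shifting $\KH$ in both directions by tensor products is familiar from the work of Corti\~nas and Thom \cite{CT07}. Push-outs along fully faithful functors of stable $\infty$-categories are used in \cite{RSW25} to realize colimits of motives. Section \ref{interval} carries out, inside linear categories, the usual iterative construction of $\mathbb A^1$-localization.

The same push-outs give two further results. The first concerns the structure of the algebras, and is modeled on a theorem of Kumjian for $C^*$-algebras \cite{Kum04}. A ring is \emph{purely infinite simple} if it is not a division ring and for each $a\neq0$ there are $u,v$ with $uav=1$, see \cite{AGP02}. Localizing invariants are recalled in Section \ref{prelim}.

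\begin{thm}\label{simple}
Let $k$ be a field. Every non-zero $k$-algebra is a unital subalgebra of a purely infinite simple $k$-algebra, in such a way that the inclusion induces an equivalence on all finitary localizing invariants. Hence, over a field, the algebra in Theorem \ref{main} can be taken to be purely infinite simple.
\end{thm}

The second is an analogue for algebras of the Kan--Thurston theorem \cite{KT76}.

\begin{thm}\label{kt}
Let $k$ be any commutative ring. For each connective differential graded $k$-algebra $A$ there is an ordinary $k$-algebra $R$ such that $E(R)\simeq E(A)$ for every localizing invariant $E$.
\end{thm}

We do not claim that the algebra in Theorem \ref{main} depends functorially on the module. For singular $k$, we only realize those $K(k)$-modules which come from $\KH(k)$-modules.

Section \ref{prelim} collects the published results that we need. Sections \ref{push} and \ref{cones} deal with push-outs, and Sections \ref{spheres} and \ref{interval} construct the cells. The theorems are proved in the last three sections. Throughout, $k$ is a commutative ring, and an unadorned tensor product is taken over $\Z$.

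\section{Linear categories and their localizing invariants}\label{prelim}

A \emph{$k$-category} is a small category enriched in $k$-modules, and functors between $k$-categories are $k$-linear. Algebras are $k$-categories with one object. The coproduct $A\amalg B$ is the disjoint union, with zero morphisms between the two parts. We write $A^\natural$ for the completion of $A$ under finite direct sums and retracts, $\Der(A)$ for the derived $\infty$-category of right $A$-modules, and $\perf(A)$ for its compact objects. A functor is a \emph{Morita equivalence} if it induces an equivalence on $\perf$. An example is $A\to A^\natural$.

A $\Z$-category $T$ is \emph{flat} if its morphism groups are torsion-free. If $A$ is a $k$-category then so is $A\otimes T$, which has objects $(a,y)$ and morphism modules $A(a,a')\otimes T(y,y')$. An object $y$ of $T$ defines a functor $A\to A\otimes T$, $a\mapsto(a,y)$, also denoted by $y$. We put $A[t]=A\otimes\Z[t]$.

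A \emph{localizing invariant} $E$ is a functor from small idempotent complete $k$-linear stable $\infty$-categories to a stable $\infty$-category which takes exact sequences, i.e.~Verdier sequences up to retracts, to cofiber sequences. It is \emph{finitary} if it preserves filtered colimits. We write $E(A)$ for $E(\perf A)$. If $T$ is flat then $E(-\otimes T)$ is again localizing.

Localizing invariants take finite coproducts to direct sums, and direct sums of functors to sums of maps. We call $A$ \emph{flasque} if $\perf(A)$ has a $k$-linear exact endofunctor $S$ with $S\simeq\id\oplus S$. In this case $E(A)=0$, since $\id_{E(A)}+E(S)=E(S)$.

We use the following facts.
\begin{enumerate}
\item Non-connective $K$-theory is a finitary localizing invariant, it agrees with Bass--Quillen $K$-theory on rings, and $K_0(A)$ is the Grothendieck group of $A^\natural$ \cite{Sch06,BGT13}. Hence
$$\KH(A)=|K(A\otimes\Z[\Delta^\bullet])|,\qquad \Z[\Delta^n]=\Z[t_0,\dots,t_n]/(t_0+\dots+t_n-1),$$
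is also a finitary localizing invariant.

\item The map $\KH(A)\to\KH(A[t])$ is an equivalence, and regular Noetherian rings are $K$-regular. If a ring homomorphism $R\to R'$ carries an ideal $I$ isomorphically onto an ideal of $R'$, then $\KH$ takes the square formed by $R$, $R'$, $R/I$ and $R'/I$ to a cartesian square. See \cite{Wei89} or \cite[\S IV.12]{Wei13}.

\item $K$-theory is lax symmetric monoidal \cite{BGT14}, and therefore so are $\KH$ and the map $K\to\KH$. Thus $K(A)$ is a $K(k)$-module and $\KH(A)$ is a $\KH(k)$-module. For $T$ flat there is a natural associative $\KH(k)$-linear pairing
\begin{equation}\label{kunneth}
\KH(A)\otimes_{K(\Z)}\KH(T)\To\KH(A\otimes T),
\end{equation}
written $\alpha\cdot\tau$ on homotopy classes. Multiplication by the class $[y]$ of an object is the map induced by the functor $y$.
\end{enumerate}
The statements in (2) extend from rings to $k$-categories. Indeed, any $k$-category is the filtered union of its full subcategories with finitely many objects, and each of these is Morita equivalent to a ring.

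\section{Push-outs along full inclusions}\label{push}

Let $C\subset D$ be a full inclusion of $k$-categories. We reserve the letters $d,d'$ for objects of $D$ which are not in $C$. Such an object defines a right and a left $C$-module,
$$U_d=D(-,d)|_C,\qquad V_d=D(d,-)|_C.$$
Following \cite[\S5]{Mur15}, we call the map induced by composition,
$$\bar c(d,d')\colon U_{d'}\otimes_CV_d\To D(d,d'),$$
a \emph{reduced composition morphism}. Its image consists of the morphisms which factor through finite sums of objects of $C$. The cokernels of these maps are therefore the morphism modules of a $k$-category $D/C$, with object set $\ob D\setminus\ob C$. There is a projection $D\to(D/C)^\natural$ sending the objects of $C$ to zero.

\begin{defn}
A full inclusion $C\subset D$ is \emph{admissible} if the modules $U_d$ and $V_d$ are projective and the maps $\bar c(d,d')$ are injective, for all $d$ and $d'$.
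\end{defn}

This is our substitute for the strongly locally pseudo-cofibrant categories of \cite[\S7]{Mur15}. The next lemma is a standard computation of a derived quotient, compare \cite{Dri04}.

\begin{lem}\label{exact}
If $C\subset D$ is admissible then $\perf(C)\to\perf(D)\to\perf(D/C)$ is an exact sequence.
\end{lem}

\begin{proof}
Extension of scalars $i_!\colon\Der(C)\to\Der(D)$ is fully faithful, and its right adjoint $i^*$ preserves colimits. The quotient $\Der(D)/\Der(C)$ is thus identified with the kernel of $i^*$, and the projection sends $X$ to the cofiber of $i_!i^*X\to X$. The compact objects of this quotient form the idempotent completion of $\perf(D)/\perf(C)$ \cite{Nee92}, which is generated by the images of the objects $d$.

Take $X=D(-,d')$ and evaluate at $d$. We find that the mapping complex from $d$ to $d'$ in the quotient is the cofiber of
$$U_{d'}\otimes^{\mathbb L}_CV_d\To D(d,d').$$
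By admissibility, this cofiber is the module $(D/C)(d,d')$ in degree zero. The induced functor from the quotient to $\perf(D/C)$ is then fully faithful on a set of generators, and takes them to generators. Hence it is an equivalence up to retracts.
\end{proof}

\begin{prop}\label{pushout}
Consider a push-out of $k$-categories
$$\xymatrix{C\ar[r]^{\subset}\ar[d]_f\ar@{}[rd]|{\text{push}}&D\ar[d]\\ B\ar[r]&P}$$
where $C\subset D$ is admissible and $f$ is arbitrary. Then $B\to P$ is an admissible full inclusion, $D/C\cong P/B$, and every localizing invariant takes this square to a push-out.
\end{prop}

\begin{proof}
We construct $P$ explicitly. Its objects are the objects $b$ of $B$ and the objects $d$. We put
\begin{align*}
P(b,b')&=B(b,b'),\\
P(b,d)&=U_d\otimes_CB(b,f-),\\
P(d,b)&=B(f-,b)\otimes_CV_d,
\end{align*}
and we define $P(d,d')$ by the following push-out of $k$-modules:
\begin{equation}\label{newhom}
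\xymatrix@C=40pt{U_{d'}\otimes_CV_d\ar[r]^-{\bar c(d,d')}\ar[d]_{u\otimes v\mapsto u\otimes1\otimes v}\ar@{}[rd]|{\text{push}}&D(d,d')\ar[d]\\
U_{d'}\otimes_CB(f-,f-)\otimes_CV_d\ar[r]&P(d,d').}
\end{equation}

Morphisms of $P$ are thus spanned by words of the forms $\beta$, $u\otimes\beta$, $\beta\otimes v$, $u\otimes\beta\otimes v$ and $\delta$, with $\beta$ in $B$ and $\delta$ in some $D(d,d')$. To compose two words we juxtapose them and compose the two adjacent letters, in $B$ or in $D$. If these letters are $v$ and $u$, then $vu$ is a morphism of $C$ by fullness. In that case we replace it with $f(vu)$ and compose it with the neighboring letters of $B$.

This rule respects the relations defining the tensor products. It also respects the relation $uv=u\otimes1\otimes v$ imposed by \eqref{newhom}, because
$$(uvu')\otimes\beta=u\otimes f(vu')\beta,\qquad \beta\otimes(v'uv)=\beta f(v'u)\otimes v,$$
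and because $\bar c$ is compatible with composition by the letters $\delta$. Associativity follows from that of $B$ and $D$. The category $P$ is generated by the images of $B$ and $D$, and all the relations we have used hold in any cocone. Hence $P$ is the push-out.

The restrictions of $P(-,d)$ and $P(d,-)$ to $B$ are obtained from $U_d$ and $V_d$ by extension of scalars, so they are projective. Their tensor product over $B$ is the lower left corner of \eqref{newhom}, and the reduced composition of $B\subset P$ is the lower horizontal arrow. Being a push-out of $\bar c(d,d')$, it is injective and has the same cokernel. This proves the first two assertions.

By Lemma \ref{exact}, a localizing invariant $E$ takes the two rows of the square to maps with cofibers $E(D/C)$ and $E(P/B)$. The induced map between these cofibers is an equivalence, which gives the last assertion.
\end{proof}

\section{Cones}\label{cones}

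Let $\Gamma$ be the $\Z$-category with two objects $0$ and $1$, thought of as $\Z$ and $\Z^{(\mathbb N)}$, whose morphisms are the integer matrices with finitely many non-zero entries in each row and each column. It is flat, $\Gamma(0,0)=\Z$, and $0$ is a retract of $1$. The reduced composition
$$\Gamma(0,1)\otimes\Gamma(1,0)\To\Gamma(1,1)$$
is the inclusion of the group $\mat$ of matrices with finitely many non-zero entries. Its cokernel $Q$ is torsion-free.

The category $\Gamma$ is Morita equivalent to the category of countable based free abelian groups with morphisms given by matrices of the same kind. The latter has the endofunctor $S(X)=X^{(\mathbb N)}$, and $S\cong\id\oplus S$. Hence $A\otimes\Gamma$ is flasque for every $k$-category $A$.

The functor $0\colon A\to A\otimes\Gamma$ is an admissible inclusion. Indeed, the modules $U_{(a,1)}$ and $V_{(a,1)}$ are countable sums of representables. The reduced compositions are the maps $A(a,a')\otimes\mat\to A(a,a')\otimes\Gamma(1,1)$, which are injective because $Q$ is flat.

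\begin{defn}
The \emph{cone} of a functor $f\colon A\to B$ is the push-out $\cone(f)$ of $A\to A\otimes\Gamma$ along $f$.
\end{defn}

\begin{prop}\label{cofiber}
For any functor $f\colon A\to B$ and any localizing invariant $E$ there is a natural cofiber sequence
$$E(A)\To E(B)\To E(\cone(f)).$$
If $g\colon S\to T$ is a functor between flat $\Z$-categories, then $\cone(g)$ is flat and $A\otimes\cone(g)\cong\cone(A\otimes g)$ for every $A$.
\end{prop}

\begin{proof}
The first assertion follows from Proposition \ref{pushout}, since $E(A\otimes\Gamma)=0$.

The morphism groups of $\cone(g)$ between an object of $T$ and any other object are sums of morphism groups of $T$. The group of morphisms from $(s,1)$ to $(s',1)$ is the push-out of
$$T(gs,gs')\otimes\mat\longleftarrow S(s,s')\otimes\mat\To S(s,s')\otimes\Gamma(1,1).$$
It is an extension of $S(s,s')\otimes Q$ by $T(gs,gs')\otimes\mat$, hence torsion-free. All these formulas commute with tensoring by the morphism modules of $A$.
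\end{proof}

A similar push-out brings us back from categories to algebras. We allow a more general cell than $k\otimes\Gamma$, for use in Section \ref{simplesec}.

\begin{prop}\label{ring}
Let $D$ be a flasque $k$-category with objects $0$ and $1$. Assume that $D(0,0)=k$, that $\{0\}\subset D$ is admissible, and that $0$ is a retract of $1$. For every $k$-category $B$ there are a full inclusion $B\subset P$ and a functor $D\to P$ such that:
\begin{enumerate}
\item $E(B)\to E(P)$ is an equivalence for every localizing invariant $E$;
\item every object of $P$ is a retract of the image of $1$.
\end{enumerate}
In particular, $P$ is Morita equivalent to the $k$-algebra $P(1,1)$.
\end{prop}

\begin{proof}
Adjoin to $B$ an object $*$ with
$$\tilde B(x,*)=\bigoplus_yB(x,y),\quad \tilde B(*,y)=\bigoplus_xB(x,y),\quad \tilde B(*,*)=k\oplus\bigoplus_{x,y}B(x,y).$$
Composition is matrix multiplication, and the summand $k$ is spanned by $\id_*$. Every object of $B$ is a retract of $*$.

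The modules $U_*$ and $V_*$ are sums of representables, and $\bar c(*,*)$ is the inclusion of the second summand of $\tilde B(*,*)$. Hence $B\subset\tilde B$ is admissible, with quotient $k$. The functor $*\colon k\to\tilde B$ splits the projection. By Lemma \ref{exact}, the inclusion of $B$ and the functor $*$ induce an equivalence $E(B)\oplus E(k)\simeq E(\tilde B)$.

Let $P$ be the push-out of $k\subset D$ along $*$. By Proposition \ref{pushout}, $E(P)$ is the cofiber of $E(*)$, which proves (1). The object $*$ is the image of $0$, so it is a retract of $1$ in $P$. This proves (2).
\end{proof}

\section{Spheres}\label{spheres}

\begin{defn}
An \emph{$n$-sphere}, $n\in\Z$, is a flat $\Z$-category $T$ with a class $\tau\in\KH_n(T)$ such that
$$-\cdot\tau\colon\Sigma^n\KH(A)\To\KH(A\otimes T)$$
is an equivalence for every $\Z$-category $A$. A $0$-sphere is \emph{pointed} if $\tau$ is the class of a chosen object.
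\end{defn}

The tensor product of an $m$-sphere and an $n$-sphere is an $(m+n)$-sphere, and if $T$ is an $n$-sphere then so is $T^\natural$. Given pointed $0$-spheres $(T_i,y_i)$, $i\geq1$, their \emph{infinite tensor product} is the colimit of
$$\Z\xrightarrow{y_1}T_1\xrightarrow{y_2}T_1\otimes T_2\xrightarrow{y_3}T_1\otimes T_2\otimes T_3\To\cdots.$$
It is a pointed $0$-sphere, since $\KH$ is finitary. Each $T_i$ maps to it by a functor which preserves the chosen object.

We say that a flat $\Z$-category $T$ \emph{satisfies the K\"unneth formula} if \eqref{kunneth} is an equivalence for every $\Z$-category $A$. If, in addition, $\KH(T)$ is a free $K(\Z)$-module on one class of degree $n$, then $T$ is an $n$-sphere.

\begin{lem}\label{kunnethlem}
The K\"unneth formula holds for the zero ring, for $\Z$, $\Z[t]$ and $(\Z\amalg\Z)^\natural$, and for the ring
$$N=\{p\in\Z[t]\,;\,p(0)=p(1)\}.$$
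If it holds for the source and the target of a functor $g$, then it holds for $\cone(g)$.
\end{lem}

\begin{proof}
The first four cases follow from additivity, homotopy invariance and Morita invariance. So does the case of $\Z\times\Z$.

For $N$, consider the square
\begin{equation}\label{milnor}
\xymatrix{N\ar[r]\ar[d]&\Z[t]\ar[d]^{(\ev_0,\ev_1)}\\ \Z\ar[r]&\Z\times\Z.}
\end{equation}
After tensoring with a ring $A$, both vertical arrows are surjective with kernel $t(t-1)A[t]$. By fact (2) of Section \ref{prelim}, $\KH(A\otimes-)$ takes \eqref{milnor} to a cartesian square, for every $\Z$-category $A$. Taking $A=\Z$, we see that $\KH(A)\otimes_{K(\Z)}\KH(-)$ does so too. The map \eqref{kunneth} is an equivalence at three vertices, hence at the fourth.

The same argument works for cones. By Proposition \ref{cofiber}, both functors take the square defining $\cone(g)$ to a push-out, and both vanish on its flasque vertex.
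\end{proof}

\begin{prop}\label{exist}
There is an $n$-sphere for every $n\in\Z$.
\end{prop}

\begin{proof}
By taking tensor products, it suffices to treat $n=\pm1$.

The cone of $\Z\to0$ satisfies the K\"unneth formula, and its $\KH$ is $\Sigma K(\Z)$. So it is a $1$-sphere.

By \eqref{milnor}, $\KH(N)$ is the pull-back of two copies of the diagonal $K(\Z)\to K(\Z)\oplus K(\Z)$. The fiber of $\KH(N)\to K(\Z)$ is therefore $\Sigma^{-1}K(\Z)$, and this map is split by the unit $\Z\to N$. Hence the cone of $\Z\to N$ has $\KH$ equivalent to $\Sigma^{-1}K(\Z)$. It satisfies the K\"unneth formula by Lemma \ref{kunnethlem}, so it is a $(-1)$-sphere.
\end{proof}

\section{An interval for polynomial homotopies}\label{interval}

In this section we construct a pointed $0$-sphere which turns $\KH$ into $K$-theory, and classes into objects.

Let $x_0$ and $x_1$ be the two objects of $\Z\amalg\Z$. Consider the functor
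$$g\colon\Z[t]\To(\Z\amalg\Z)^\natural$$
which sends the unique object to $x_0\oplus x_1$, and $t$ to the projection onto $x_1$. Define $\Lambda=\cone(g)$. We regard $x_0$ and $x_1$ as objects of $\Lambda$.

\begin{lem}\label{lambda}
The pair $(\Lambda,x_0)$ is a pointed $0$-sphere. For every $k$-category $A$ we have:
\begin{enumerate}
\item $x_0+x_1=0$ as maps $K_*(A)\to K_*(A\otimes\Lambda)$;
\item $x_0\ev_0=x_0\ev_1$ as maps $K_*(A[t])\to K_*(A\otimes\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $A\otimes g$ is the direct sum of $x_0\ev_0$ and $x_1\ev_1$. For $A=\Z$, homotopy invariance identifies $\KH(g)$ with the diagonal of $K(\Z)$. So $\KH(\Lambda)$ is free on $[x_0]$, and the first assertion follows from Lemma \ref{kunnethlem}.

By Proposition \ref{cofiber}, $x_0\ev_0+x_1\ev_1=0$ on $K_*(A[t])$. Restricting along $A\subset A[t]$ gives (1). Substituting (1) into the same equation gives (2).
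\end{proof}

Let $\Lambda^\infty$ be the infinite tensor product of copies of $(\Lambda,x_0)$.

\begin{prop}\label{regular}
For every $k$-category $A$, the category $A\otimes\Lambda^\infty$ is $K$-regular, and there are equivalences
$$K(A\otimes\Lambda^\infty)\xrightarrow{\ \sim\ }\KH(A\otimes\Lambda^\infty)\xleftarrow{\ \sim\ }\KH(A).$$
Moreover, every element of $\KH_0(A\otimes\Lambda^\infty)$ is the class of an object of $(A\otimes\Lambda^\infty)^\natural$.
\end{prop}

\begin{proof}
The right-hand map is an equivalence because $\Lambda^\infty$ is a pointed $0$-sphere. Put
$$E_*(A)=K_*(A\otimes\Lambda^\infty)=\colim_mK_*(A\otimes\Lambda^{\otimes m}).$$
An element of $E_*(A[t])$ comes from some $K_*((A\otimes\Lambda^{\otimes m})[t])$. By Lemma \ref{lambda} (2), its two evaluations agree in $K_*(A\otimes\Lambda^{\otimes(m+1)})$. Thus $\ev_0=\ev_1\colon E_*(A[t])\to E_*(A)$ for every $A$.

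Apply this to $A[s]$, and precompose with the functor $A[s]\to A[s][t]$ given by $s\mapsto st$. We find that the identity of $E_*(A[s])$ equals the map induced by $s\mapsto0$. So $E_*(A)\cong E_*(A[s])$ for every $A$. By induction on the number of variables, $A\otimes\Lambda^\infty$ is $K$-regular. The simplicial spectrum defining its $\KH$ is then homotopically constant, and the left-hand map is an equivalence.

Finally, an element of $\KH_0(A\otimes\Lambda^\infty)=E_0(A)$ comes from a difference $[p]-[q]$ of objects of some $(A\otimes\Lambda^{\otimes m})^\natural$. By Lemma \ref{lambda} (1), at the next stage it becomes the class of $(p,x_0)\oplus(q,x_1)$.
\end{proof}

\section{The realization theorem}

We first show that all homotopy classes are represented by functors out of spheres, after a single enlargement of the target which does not change $\KH$.

\begin{prop}\label{represent}
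There are $n$-spheres $(T_n,\tau_n)$, $n\in\Z$, and a pointed $0$-sphere $(W,w)$ with the following property. For every $k$-category $A$ and every $\alpha\in\KH_n(A)$ there is a functor
$$k\otimes T_n\To(A\otimes W)^\natural$$
which sends $1\cdot\tau_n$ to $\alpha\cdot[w]$.
\end{prop}

\begin{proof}
Choose an $n$-sphere $T_n'$ by Proposition \ref{exist}, and put $T_n=T_n'\otimes\Lambda^\infty$. By Proposition \ref{regular}, the generator $\tau_{-n}\cdot\tau_n$ of the $0$-sphere $T_{-n}\otimes T_n$ is the class of an object $w_n$ of
$$W_n=(T_{-n}\otimes T_n)^\natural.$$
Let $(W,w)$ be the infinite tensor product of the pointed $0$-spheres $(W_n,w_n)$, $n\in\Z$, taken in some order.

Let $\alpha\in\KH_n(A)$. Again by Proposition \ref{regular}, $\alpha\cdot\tau_{-n}\in\KH_0(A\otimes T_{-n})$ is the class of an object $p$ of $(A\otimes T_{-n})^\natural$. Regard $p$ as a functor with source $k$, and form the composite
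$$k\otimes T_n\xrightarrow{p\otimes T_n}(A\otimes T_{-n})^\natural\otimes T_n\To(A\otimes W_n)^\natural\To(A\otimes W)^\natural.$$
In the third term, the image of $1\cdot\tau_n$ is
$$[p]\cdot\tau_n=\alpha\cdot\tau_{-n}\cdot\tau_n=\alpha\cdot[w_n].$$
In the last term it is therefore $\alpha\cdot[w]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relative}]
We construct functors $A=A_0\to A_1\to\cdots$ and compatible module maps $\varphi_m\colon\KH(A_m)\to M$, starting with $\varphi_0=\varphi$. Write $F_m$ for the fiber of $\varphi_m$.

Suppose that $A_m$ and $\varphi_m$ are given. Choose a free module and a map
$$L=\bigoplus_{i\in I}\Sigma^{n_i}\KH(k)\To F_m$$
which is surjective on homotopy groups. Let $\alpha_i\in\KH_{n_i}(A_m)$ be the image of the $i$th generator. Applying Proposition \ref{represent} to each $\alpha_i$, we obtain a functor
$$f\colon\coprod_{i\in I}k\otimes T_{n_i}\To(A_m\otimes W)^\natural.$$
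Define $A_{m+1}=\cone(f)$. It receives a functor from $A_m$ through $w\colon A_m\to(A_m\otimes W)^\natural$, and $w$ induces an equivalence on $\KH$.

Since $\KH$ is finitary and the $T_{n_i}$ are spheres, the classes $1\cdot\tau_{n_i}$ identify the $\KH$ of the source of $f$ with $L$. A map out of a free module is determined up to homotopy by the images of the generators. Hence $\KH(f)$ is identified with the composite $L\to F_m\to\KH(A_m)$. By Proposition \ref{cofiber}, $\KH(A_{m+1})$ is the cofiber of this composite.

Take vertical cofibers in the following map of fiber sequences:
$$\xymatrix{L\ar@{=}[r]\ar[d]&L\ar[r]\ar[d]&0\ar[d]\\ F_m\ar[r]&\KH(A_m)\ar[r]^-{\varphi_m}&M.}$$
This gives an extension $\varphi_{m+1}\colon\KH(A_{m+1})\to M$ of $\varphi_m$ whose fiber $F_{m+1}$ is the cofiber of $L\to F_m$. In particular, $F_m\to F_{m+1}$ vanishes on homotopy groups.

Let $A_\infty=\colim_mA_m$. The maps $\varphi_m$, together with the homotopies relating consecutive ones, define a map
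$$\KH(A_\infty)\simeq\colim_m\KH(A_m)\To M.$$
Its fiber is $\colim_mF_m\simeq0$, so it is an equivalence extending $\varphi$.

By Proposition \ref{regular}, $B=A_\infty\otimes\Lambda^\infty$ is $K$-regular and $\KH(A_\infty)\simeq\KH(B)$. Apply Proposition \ref{ring} to $B$ with $D=k\otimes\Gamma$, and put $R=P(1,1)$. The algebra $R$ has the same localizing invariants as $B$. This applies to $\KH$ and to all the invariants $K(-\otimes\Z[t_1,\dots,t_n])$, so $R$ is $K$-regular and $\KH(R)\simeq M$.

The functor $A\to P$ sends the unique object of $A$ to a retract of $1$. A choice of retraction turns it into the required homomorphism $A\to R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $k$ is regular Noetherian, $K(k)\to\KH(k)$ is an equivalence of commutative ring spectra. Given a $K(k)$-module $M$, apply Theorem \ref{relative} to the zero algebra and the map $0\to M$. We obtain $R$ with $K(R)\simeq\KH(R)\simeq M$ as $K(k)$-modules. For the last assertion take $k=\Z$, and recall that the $K$-theory of any ring is a $K(\Z)$-module.
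\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
The ring spectrum $K(k)$ is connective and $K_0(k)=\Z$, so truncation gives a map of ring spectra $K(k)\to H\Z$. Hence $\bigoplus_n\Sigma^nHG_n$ is a $K(k)$-module, and Theorem \ref{main} applies. For the second assertion use a single summand with $n\geq1$, and recall that $BGL(R)^+$ is the base point component of $\Omega^\infty K(R)$.
\end{proof}

\section{Simple algebras}\label{simplesec}

In this section $k$ is a field.

\begin{lem}\label{step}
Every non-zero $k$-algebra $A$ has an injective unital homomorphism $\psi\colon A\to A'$ such that:
\begin{enumerate}
\item $\psi$ induces an equivalence on all localizing invariants;
\item for each $0\neq a\in A$ there are $u,v\in A'$ with $u\psi(a)v=1$;
\item $A'$ has an idempotent different from $0$ and $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be a vector space of infinite dimension, at least $\dim A$, and put $H=A\otimes_kV$. Left multiplication defines $\rho\colon A\to\operatorname{End}_k(H)$. If $a\neq0$ then $\rho(a)$ has rank $\dim H$, so $\id_H$ factors through $\rho(a)$.

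Let $D$ be the full subcategory of vector spaces with objects $0=k$ and $1=H$. It is flasque, because it is Morita equivalent to the category of vector spaces of dimension at most $\dim H$, which has countable sums. The inclusion $\{0\}\subset D$ is admissible, since $H\otimes_kH^*\to\operatorname{End}_k(H)$ is injective.

Apply Proposition \ref{ring} to $D$ and $B=A$. We obtain a full inclusion $A\subset P$ and a functor $\sigma\colon D\to P$. Let $x$ be the object of $A$, and let $A'$ be the endomorphism algebra of $X=x\oplus1$ in $P^\natural$. Define
$$\psi(a)=a\oplus\sigma\rho(a).$$
This homomorphism is unital and injective. The projection onto $x$ proves (3).

The inclusion $A'\subset P^\natural$ is a Morita equivalence. Its composite with $\psi$ is the direct sum of $A\subset P$ and a functor which factors through the flasque category $D$. This proves (1).

If $a\neq0$, then the identity of the object $1$ factors through $\sigma\rho(a)$, hence through $\psi(a)$. The object $X$ is a retract of $1\oplus1$, and $1\oplus1\cong1$ because $H\oplus H\cong H$. So $\id_X$ factors through $\psi(a)$, which is (2).
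\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Iterate Lemma \ref{step} and take the union of $A\subset A'\subset A''\subset\cdots$. By (2) and (3), the union is purely infinite simple. By (1), the inclusion of $A$ induces an equivalence on all finitary localizing invariants.

For the last assertion, note that the algebra in Theorem \ref{main} can be assumed to be non-zero. Indeed, its product with the flasque algebra $k\otimes\Gamma(1,1)$ has the same $K$-theory.
\end{proof}

\section{Simplicial algebras}

Connective differential graded $k$-algebras and simplicial $k$-algebras have equivalent homotopy theories \cite{SS03}. The algebra in Theorem \ref{kt} is therefore the realization $|R_\bullet|$ of a simplicial $k$-algebra $R_\bullet$.

Let $P_n=R_\bullet[\Delta^n]$ be the free simplicial right $R_\bullet$-module on the standard $n$-simplex. The map $P_n\to P_0$ induced by $\Delta^n\to\Delta^0$ is a split epimorphism. Denote its kernel by $N_n$. Let $G$ be the full subcategory of simplicial $R_\bullet$-modules with objects $P_0,N_1,N_2,\dots$, and let $G_+\subset G$ be the full subcategory on the objects $N_n$, $n\geq1$. Both are ordinary $k$-categories.

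\begin{prop}\label{quotient}
There is an exact sequence $\perf(G_+)\to\perf(G)\to\perf(|R_\bullet|)$.
\end{prop}

\begin{proof}
Let $\mathscr M$ be the $\infty$-category of right $R_\bullet$-modules in $\operatorname{Fun}(\Delta^{\mathrm{op}},\Der(k))$. The module $P_n$ corepresents $X\mapsto X_n$. Hence the $P_n$ are compact generators of $\mathscr M$, and the mapping complexes between them are concentrated in degree zero. The same holds for the objects of $G$, since $P_n\cong P_0\oplus N_n$. Derived Morita theory then gives a $k$-linear equivalence $\mathscr M\simeq\Der(G)$.

Realization is symmetric monoidal, because $\Delta^{\mathrm{op}}$ is sifted. So it induces a functor $\mathscr M\to\Der(|R_\bullet|)$. The right adjoint sends a module to the corresponding constant simplicial object, on which $R_\bullet$ acts through $|R_\bullet|$.

Since $\Delta^{\mathrm{op}}$ is weakly contractible, the counit is an equivalence, and the unit is an equivalence at $X$ exactly when $X$ is homotopically constant. This last condition says that the degeneracy $X_0\to X_n$ is an equivalence for all $n\geq1$. Equivalently, the mapping complex from $N_n$ to $X$ vanishes for all $n\geq1$.

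Thus $\Der(|R_\bullet|)$ is the quotient of $\Der(G)$ by the localizing subcategory generated by the compact objects $N_n$. That subcategory is $\Der(G_+)$. Passing to compact objects \cite{Nee92} gives the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kt}]
Let $B$ be the cone of the inclusion $G_+\subset G$. For any localizing invariant $E$, Propositions \ref{quotient} and \ref{cofiber} identify both $E(|R_\bullet|)$ and $E(B)$ with the cofiber of $E(G_+)\to E(G)$. Proposition \ref{ring}, applied to $B$ with $D=k\otimes\Gamma$, gives an ordinary $k$-algebra $R$, independent of $E$, with $E(R)\simeq E(B)$.
\end{proof}

\begin{rem}
The connectivity hypothesis cannot be dropped. Over a field, the perfect complexes on an elliptic curve form the perfect derived category of a differential graded algebra whose Hochschild homology is non-zero in degree $-1$. No ordinary algebra has this property. Nevertheless, by Theorems \ref{main} and \ref{simple}, the $K$-theory spectrum of any $k$-linear differential graded category over a field $k$ is that of an ordinary simple $k$-algebra.
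\end{rem}

\begin{thebibliography}{RSW25}

\bibitem[ABC09]{ABC09}
P.~Ara, M.~Brustenga, and G.~Corti\~nas, \emph{$K$-theory of Leavitt path algebras}, M\"unster J. Math. \textbf{2} (2009), 5--33.

\bibitem[AGP02]{AGP02}
P.~Ara, K.~R. Goodearl, and E.~Pardo, \emph{$K_0$ of purely infinite simple regular rings}, $K$-Theory \textbf{26} (2002), 69--100.

\bibitem[BD78]{BD78}
G.~M. Bergman and W.~Dicks, \emph{Universal derivations and universal ring constructions}, Pacific J. Math. \textbf{79} (1978), 293--337.

\bibitem[Ber74]{Ber74}
G.~M. Bergman, \emph{Coproducts and some universal ring constructions}, Trans. Amer. Math. Soc. \textbf{200} (1974), 33--88.

\bibitem[BGT13]{BGT13}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013), 733--838.

\bibitem[BGT14]{BGT14}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{Uniqueness of the multiplicative cyclotomic trace}, Adv. Math. \textbf{260} (2014), 191--232.

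\bibitem[CT07]{CT07}
G.~Corti\~nas and A.~Thom, \emph{Bivariant algebraic $K$-theory}, J. Reine Angew. Math. \textbf{610} (2007), 71--123.

\bibitem[Dri04]{Dri04}
V.~Drinfeld, \emph{DG quotients of DG categories}, J. Algebra \textbf{272} (2004), 643--691.

\bibitem[KT76]{KT76}
D.~M. Kan and W.~P. Thurston, \emph{Every connected space has the homology of a $K(\pi,1)$}, Topology \textbf{15} (1976), 253--258.

\bibitem[Kum04]{Kum04}
A.~Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. \textbf{217} (2004), 275--289.

\bibitem[KV71]{KV71}
M.~Karoubi and O.~Villamayor, \emph{$K$-th\'eorie alg\'ebrique et $K$-th\'eorie topologique I}, Math. Scand. \textbf{28} (1971), 265--307.

\bibitem[Mit90]{Mit90}
S.~A. Mitchell, \emph{The Morava $K$-theory of algebraic $K$-theory spectra}, $K$-Theory \textbf{3} (1990), 607--626.

\bibitem[Mur15]{Mur15}
F.~Muro, \emph{Dwyer--Kan homotopy theory of enriched categories}, J. Topol. \textbf{8} (2015), 377--413, \texttt{arXiv:1201.1575}.

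\bibitem[Nee92]{Nee92}
A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 547--566.

\bibitem[PW89]{PW89}
E.~K. Pedersen and C.~A. Weibel, \emph{$K$-theory homology of spaces}, Algebraic topology (Arcata, 1986), Lecture Notes in Math., vol. 1370, Springer, 1989, pp.~346--361.

\bibitem[RSW24]{RSW24}
M.~Ramzi, V.~Sosnilo, and C.~Winges, \emph{Every spectrum is the $K$-theory of a stable category}, \texttt{arXiv:2401.06510}, 2024.

\bibitem[RSW25]{RSW25}
M.~Ramzi, V.~Sosnilo, and C.~Winges, \emph{Every motive is the motive of a stable $\infty$-category}, \texttt{arXiv:2503.11338}, 2025.

\bibitem[Sch06]{Sch06}
M.~Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. \textbf{253} (2006), 97--134.

\bibitem[SS03]{SS03}
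S.~Schwede and B.~Shipley, \emph{Equivalences of monoidal model categories}, Algebr. Geom. Topol. \textbf{3} (2003), 287--334.

\bibitem[SW92]{SW92}
A.~A. Suslin and M.~Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. (2) \textbf{136} (1992), 51--122.

\bibitem[Tho95]{Tho95}
R.~W. Thomason, \emph{Symmetric monoidal categories model all connective spectra}, Theory Appl. Categ. \textbf{1} (1995), 78--118.

\bibitem[Wag72]{Wag72}
J.~B. Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology \textbf{11} (1972), 349--370.

\bibitem[Wei89]{Wei89}
C.~A. Weibel, \emph{Homotopy algebraic $K$-theory}, Algebraic $K$-theory and algebraic number theory (Honolulu, 1987), Contemp. Math., vol.~83, Amer. Math. Soc., 1989, pp.~461--488.

\bibitem[Wei13]{Wei13}
C.~A. Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics, vol. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

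\end{document}
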